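# Global regularity for the massive Maxwell–Klein–Gordon and abelian Higgs equations in 4+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krieger and Lührmann proved global regularity, a priori bounds and scattering for the massless Maxwell–Klein–Gordon system on $\mathbb R^{1+4}$. We extend all three conclusions to the system with an energy-critical defocusing quartic potential of arbitrary strength. We also allow an arbitrary mass term, and prove global regularity for all smooth data, with no size, symmetry or decay assumption. This covers the massive Maxwell–Klein–Gordon equation and the abelian Higgs model.

## 1. Introduction

On $\mathbb R^{1+4}$ with metric $\mathbf m=\operatorname{diag}(-1,1,1,1,1)$, let $D_\alpha=\partial_\alpha+iA_\alpha$ and $F=dA$. We study
$$\partial^\beta F_{\alpha\beta}=\operatorname{Im}(\phi\overline{D_\alpha\phi}),\qquad D^\alpha D_\alpha\phi=\mu\phi+\lambda|\phi|^2\phi .\tag{1.1}$$
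For $\lambda=0$ this is the Maxwell–Klein–Gordon (MKG) system, massless if $\mu=0$ and massive if $\mu>0$. For $\lambda>0$ and $\mu=-\lambda v^2$ it is the abelian Higgs model with potential $\frac\lambda4(|\phi|^2-v^2)^2$. In this dimension the gauge coupling and the quartic potential are both energy critical. Put
$$\mathcal E(t)=\int_{\mathbb R^4}\frac14\sum_{\alpha,\beta}F_{\alpha\beta}^2+\frac12\sum_\alpha|D_\alpha\phi|^2+\frac\lambda4|\phi|^4\,dx .$$
The conserved energy is $\mathcal E+\frac\mu2\|\phi\|_{L^2}^2$.

Write $u[t]=(u,\partial_tu)(t)$, $A_x=(A_1,\dots,A_4)$ and $\mathcal H=\dot H^1\times L^2$. As in [KL], smooth data $(A_x,\phi)[0]$ are *admissible* if $A_x[0]$ is divergence free and $O(\langle x\rangle^{-3})$, and $\phi[0]$ and $F_{jk}[0]$ are Schwartz. The space $S^1$, recalled in §2, controls all energy-level Strichartz norms.

**Previous results.**

- For $\mu=\lambda=0$, Krieger, Sterbenz and Tataru [KST] treated small energy. Krieger and Lührmann [KL] proved global regularity, a bound $\|(A_x,\phi)\|_{S^1}\le K(\mathcal E)$, and scattering for all admissible data. Independently, Oh and Tataru [OT1–OT3] proved global well-posedness and modified scattering for all finite energy data.
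- For $\mu>0$, $\lambda=0$, Gavrus [Ga] proved global well-posedness and modified scattering for small critical data. He states the large data problem as open [Ga, §1.1].
- In $3+1$ dimensions, where the gauge coupling is subcritical, large data global existence is due to Eardley and Moncrief [EM] for quartic potentials and to Keel [Ke] for the critical sextic potential.
- For $A=0$, $\mu=0$ and real $\phi$, (1.1) is the critical wave equation treated by Grillakis [Gr] and Shatah–Struwe [SS].

To our knowledge, large data global regularity for (1.1) was known only for $\mu=\lambda=0$. We prove the following.

**Theorem 1.** *Let $\lambda\ge0$ and $\mu\in\mathbb R$. Every admissible data set has a unique global admissible solution of (1.1) in the Coulomb gauge.*

*(a) If $\mu=0$ and $\mathcal E(0)\le E$, then*
$$\|(A_x,\phi)\|_{S^1(\mathbb R)}\le K(E,\lambda),$$
*and $A_x$ and $\phi$ scatter in $\mathcal H$ to free waves as $t\to\pm\infty$. Any two such solutions satisfy*
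$$\|A_x-A_x'\|_{\ell^1S^1(\mathbb R)}+\|\phi-\phi'\|_{S^1(\mathbb R)}\le C(E,\lambda)\big(\|(A_x-A'_x)[0]\|_{\ell^1\mathcal H}+\|(\phi-\phi')[0]\|_{\mathcal H}\big).$$

*(b) For any $\mu$, if $\mathcal E(0)+\|\phi[0]\|_{\dot H^{-1}\times\dot H^{-1}}\le E$, then $\|(A_x,\phi)\|_{S^1([-T,T])}\le K(E,\lambda,\mu,T)$ for all $T<\infty$.*

**Theorem 2.** *Let $\lambda\ge0$ and $\mu\in\mathbb R$. Let $(a,e,f,g)\in C^\infty(\mathbb R^4)$ satisfy the Gauss constraint $\partial^je_j=\operatorname{Im}(f\bar g)$. Then (1.1) has a smooth solution on $\mathbb R^{1+4}$ with $(A_j,F_{0j},\phi,D_0\phi)|_{t=0}=(a_j,e_j,f,g)$. It is unique up to gauge transformations.*

The main theorem of [KL] is contained in the case $\mu=\lambda=0$ of Theorem 1, and we use it as an input. The case $\mu>0$, $\lambda=0$ settles the global regularity part of the problem in [Ga]. The parameter range in Theorem 2 is optimal: if $\lambda<0$, large real constant data with $A=0$ blow up. We do not claim scattering for $\mu\ne0$, and we do not treat data of merely finite energy.

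**Method.** Sections 3–4 prove a large data Lipschitz estimate. Together with the theorem of [KL], it reduces the problem to bounding $\|\phi\|_{L^5_{t,x}}$. The use of uniform critical bounds to absorb lower order terms follows [TVZ].

Section 5 shows that small flux through a long light cone forces small potential energy inside it. This is the analogue of the non-concentration lemma of [Gr, SS]. Their dilation identity has no sign in the presence of the Maxwell field. We use instead the multiplier of [ST, OT3] and a compactness argument. Section 6 obtains the uniform bound by counting concentration bubbles, in the spirit of [Bo, Na].

## 2. Preliminaries

### 2.1. The Coulomb gauge

Let $J_\alpha=-\operatorname{Im}(\phi\overline{D_\alpha\phi})=-\operatorname{Im}(\phi\overline{\partial_\alpha\phi})+A_\alpha|\phi|^2$. The scalar equation gives $\partial^\alpha J_\alpha=0$. If $\partial^jA_j=0$ and $\mathcal P$ is the Leray projection, (1.1) becomes
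$$\Box A_x=\mathcal PJ_x,\qquad \Delta A_0=J_0,\qquad \Delta\partial_tA_0=\partial^jJ_j,\tag{2.1}$$
$$\Box\phi+2iA^\alpha\partial_\alpha\phi=i(\partial_tA_0)\phi+A^\alpha A_\alpha\phi+\mu\phi+\lambda|\phi|^2\phi .\tag{2.2}$$
The component $A_0\in\dot H^1$ is determined by the coercive equation
$$(-\Delta+|\phi|^2)A_0=\operatorname{Im}(\phi\overline{\partial_t\phi}).\tag{2.3}$$
The diamagnetic and Sobolev inequalities give, as in [KL, §7.1],
$$\|\nabla_{t,x}(A,\phi)(t)\|_{L^2}+\|(A,\phi)(t)\|_{L^4}\le C(\mathcal E(t)).\tag{2.4}$$

Put $g=D_0\phi$ and $U=(A_x,\partial_tA_x,\phi,g)$. Let $\|U\|_s$ be its norm in $H^s\times H^{s-1}\times H^s\times H^{s-1}$. A solution is *admissible* if $U$ is continuous in all these norms and has admissible data at each time.

**Lemma 2.1.** *Admissible data have a unique local admissible solution. It continues past a finite time $T_*$ if $\sup_{t<T_*}\|U\|_2+\|(A_x,\phi)\|_{L^1([0,T_*);L^\infty)}<\infty$.*

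*Proof.* Write the system as $\Box A_x=\mathcal PJ_x$ together with
$$\partial_t\phi=g-iA_0\phi,\qquad \partial_tg=D^jD_j\phi-iA_0g-\mu\phi-\lambda|\phi|^2\phi,\qquad A_0=-\Delta^{-1}\operatorname{Im}(\phi\bar g).$$
This is a semilinear perturbation of the free wave equation. For integers $s\ge3$ we have $\|A_0\|_{L^\infty}\lesssim\|U\|_2^2$ and $\|\nabla A_0\|_{H^{s-1}}\lesssim\|U\|_2\|U\|_s$. By Moser's product estimates and the embeddings $H^1\subset L^4$ and $H^2\subset L^8$, the nonlinearity is locally Lipschitz in $\|\cdot\|_s$ and has norm at most
$$C(\|U\|_2)\,(1+\|(A_x,\phi)\|_{L^\infty})\,\|U\|_s .$$
Existence, uniqueness and the continuation criterion follow.

The function $\phi$ solves a linear wave equation whose coefficients are bounded with all derivatives. It therefore stays Schwartz, by weighted energy estimates. So does $F_{jk}$, since $\Box F_{jk}=\partial_jJ_k-\partial_kJ_j$. Finally, $A_j=\Delta^{-1}\partial^kF_{kj}$ gives the decay of $A_x[t]$. ∎

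### 2.2. Function spaces

We use the spaces of [KST, §3] and [KL, §2]. The projections $P_k$, $Q_j$ and $P_l^\omega$ localize to $|\xi|\sim2^k$, to $||\tau|-|\xi||\sim2^j$, and to a cap $\omega$ of diameter $2^l$. Write $u_k=P_ku$, $L^qL^r=L^q_tL^r_x$ and $\|u\|_{\ell^pX}^p=\sum_k\|u_k\|_X^p$. Set
$$N=\ell^2\big(L^1L^2+X_1^{0,-1/2}\big),\qquad \|f\|_{X_1^{0,-1/2}}=\sum_j2^{-j/2}\|Q_jf\|_{L^2L^2},\qquad \mathcal M=\ell^1L^2\dot H^{-1/2},$$
$$\|u\|_{S^1}^2=\sum_k\|\nabla_{t,x}u_k\|_{S_k}^2+\|\Box u\|_{\mathcal M}^2,\qquad \|u\|_Z=\sum_k\sup_{l<C}\Big(\sum_\omega2^l\|P_l^\omega Q_{k+2l}u_k\|_{L^1L^\infty}^2\Big)^{1/2}.$$
The seminorm $Z$ vanishes on free waves. Outside the quoted estimates, we use only that $\|v\|_{S_k}$ controls:

- $\|v\|_{L^\infty L^2}$ and $2^{-5k/6}\|v\|_{L^2L^6}$;
- the $\ell^2$ sums over $\omega$ of these two norms of $P_l^\omega Q_{<k+2l}v$, uniformly in $l<0$;
- $\sup_j2^{j/2}\|Q_jv\|_{L^2L^2}$.

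Norms on a compact interval $I$ are defined by restriction. For a solution on a noncompact interval we take the supremum over compact subintervals. Sharp time cutoffs are bounded on $S_k$ and $N$ [OT2, §3]. Hence extension by free waves realizes the $S^1(I)$ norm up to a constant, and for adjacent intervals
$$\|u\|_{S^1(I\cup I')}\lesssim\|u\|_{S^1(I)}+\|u\|_{S^1(I')}.\tag{2.5}$$

We also use
$$\|u\|_{\mathcal D}^2=\sum_k2^{-5k/3}\|\nabla_{t,x}u_k\|_{L^2L^6}^2,\qquad \|u\|_{\mathcal R}=\|\nabla_{t,x}u\|_{\ell^2L^\infty L^2}+\|u\|_{\mathcal D},$$
$$\|u\|_Y=\|\nabla_{t,x}u\|_{\ell^2L^\infty L^2\cap L^2\dot H^{1/2}}.$$
Both $S^1$ and $Y$ embed in $\mathcal R$, and $\|u\|_{L^2L^8}\lesssim\|u\|_{\mathcal D}$. The quantity $\|u\|_{\mathcal D(I)}^2$ is additive in $I$.

### 2.3. Quoted results

**Theorem A** ([KL, Theorem 1.2], in the $S^1$ form proved there). *If $\mu=\lambda=0$, admissible data with $\mathcal E\le E$ have a global admissible solution with $\|(A_x,\phi)\|_{S^1(\mathbb R)}\le K_0(E)$.*

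**Theorem B** ([KL, Theorem 3.1]). *Let $B$ be a real divergence-free free wave, and let $\Box_B^p=\Box+2i\sum_kP_{\le k-C}B^j\,\partial_jP_k$. Then*
$$\|u\|_{S^1}\le C(\|B[t_0]\|_{\mathcal H})\big(\|u[t_0]\|_{\mathcal H}+\|\Box_B^pu\|_{N\cap\mathcal M}\big).$$

This localizes to intervals by extending the source, since for the smooth $B$ used below uniqueness follows from Gronwall's inequality. The case $B=0$ is the energy estimate of [KST]. It shows that admissible solutions have $A_x\in\ell^1S^1$ and $\phi\in S^1$ on compact intervals.

Let $\Box^{-1}$ be the Duhamel operator with zero data at $t_0$. Define the potential generated by a current $j$, and the quadratic potential, by
$$\mathbf G(j)=(\Delta^{-1}j_0,\ \Box^{-1}\mathcal Pj_x),\qquad \mathbf A(u,v)=\mathbf G\big(-\tfrac12\operatorname{Im}(u\overline{\partial_\alpha v}+v\overline{\partial_\alpha u})\big).$$
Let $\mathcal N_{ij}(u,v)=\partial_iu\,\partial_jv-\partial_ju\,\partial_iv$. For divergence-free $B$ we have
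$$\mathcal P_j(u\nabla v)=\Delta^{-1}\partial^i\mathcal N_{ij}(u,v),\qquad B^j\partial_jw=\sum_{i,j}\mathcal N_{ij}(\Delta^{-1}\partial_iB_j,w).\tag{2.6}$$
For a dyadic expression, $d$ denotes the difference between its largest and smallest frequency index.

**Theorem C** ([KST, §§3, 4, 12]). *There are absolute constants $c,C_0>0$ such that, with $d=d(k,k_1,k_2)$ and $B$ divergence free,*
$$\|P_k\mathcal N_{ij}(u_{k_1},v_{k_2})\|_N\lesssim2^k2^{-cd}\|u_{k_1}\|_{S^1}\|v_{k_2}\|_{S^1},\tag{2.7}$$
$$\|B^j\partial_jw\|_N\lesssim(\|B\|_{\ell^1S^1}+\|B\|_Z)\|w\|_{S^1},\qquad \|\Box^{-1}f\|_Z\lesssim\|f\|_{\ell^1L^1L^2}.\tag{2.8}$$
*If $k\ge\min(k_1,k_2)-C_0$, then*
$$\|P_k\mathbf A_x(u_{k_1},v_{k_2})\|_Z\lesssim2^{-cd}\|u_{k_1}\|_{S^1}\|v_{k_2}\|_{S^1}.\tag{2.9}$$
*If $k<\min(k_1,k_2,k_3)-C_0$, then*
$$\|(P_k\mathbf A^\alpha(u_{k_1},v_{k_2}))\,\partial_\alpha w_{k_3}\|_N\lesssim2^{-c(\min_ik_i-k)}\|u_{k_1}\|_{S^1}\|v_{k_2}\|_{S^1}\|w_{k_3}\|_{S^1}.\tag{2.10}$$

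Estimates (2.7)–(2.9) are the bilinear bounds of [KST, Theorem 12.1], together with the embedding in §3 there. Estimate (2.10) is the dyadic form of the main trilinear bound of [KST], which uses the Machedon–Sterbenz cancellation between $\mathbf A_0$ and $\mathbf A_x$. In the decomposition of [KST, §4], the parts estimated bilinearly gain $2^{-c(k_1-k)}$, and the three quadrilinear null forms gain $2^{-c(\min_ik_i-k)}$. The same bounds are used in [KL, §7.3].

## 3. Divisible estimates

In this section norms are taken over $I=[t_0,t_1]$, and constants do not depend on $I$. We write $\Theta\lesssim[u]_X\,\Theta'$ if for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$\Theta\le(\varepsilon\|u\|_X+C_\varepsilon\|u\|_{\mathcal D})\,\Theta'.$$
Refinements of this kind appear in [KL, §7.3] and [OT2, §4]. We prove the versions needed for differences of solutions.

We use the following principle. Suppose the dyadic pieces of a multilinear expression gain a factor $2^{-cd}$. By Cauchy–Schwarz, the pieces with $d>M$ then sum to at most $\varepsilon$ times the product of the norms, for $M$ large. So the refined bound is needed only for $d\le M$, with constants depending on $M$.

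**Lemma 3.1.** *With $\partial$ any space-time derivative,*
$$\|u\,\partial v\|_{\mathcal M}\lesssim[u]_{\mathcal R}\|v\|_{\mathcal R},\qquad \|u\,\partial v\|_{\mathcal M}\lesssim[v]_{\mathcal R}\|u\|_{\mathcal R},\tag{3.1}$$
$$\|uvw\|_{\ell^1L^1L^2\cap\mathcal M}\le\big(\varepsilon\|u\|_{\mathcal R}+C_\varepsilon\sup_k\|u_k\|_{L^5L^5}\big)\|v\|_{\mathcal R}\|w\|_{\mathcal R},\tag{3.2}$$
$$\|ug\|_{\ell^2L^\infty\dot H^{-1}\cap L^2\dot H^{-1/2}}\lesssim\|u\|_{\mathcal R}\|g\|_{L^\infty L^2}.\tag{3.3}$$
*The left side of (3.2) is also $\lesssim[u]_{\mathcal R}\|v\|_{\mathcal R}\|w\|_{\mathcal R}$.*

*Proof.* Normalize each dyadic input in $\mathcal R$. The norms of $u_k$ in $L^\infty L^2$, $L^\infty L^\infty$, $L^2L^6$ and $L^2L^\infty$ are then at most constants times $2^{-k}$, $2^k$, $2^{-k/6}$ and $2^{k/2}$.

Consider $P_k(u_{k_1}\partial v_{k_2})$. If $k\ge\max(k_1,k_2)-5$, put the lower frequency in $L^2L^\infty$ and the higher in $L^\infty L^2$. Otherwise use $L^2L^6\times L^\infty L^2$ and Bernstein's inequality from $L^{3/2}_x$. Both cases give $2^{-d/6}$. For $d\le M$, put either factor in $L^2L^6$ and the other in $L^\infty L^3$. This proves (3.1).

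For (3.2), order the input frequencies as $k_1\le k_2\le k_3$. Put the highest in $L^\infty L^2$, the middle in $L^2L^6$, and the lowest in $L^2L^\infty$ or $L^\infty L^\infty$. Bernstein's inequality from $L^{3/2}_x$ bounds the output at frequency $2^k$, in $L^1L^2$ and $L^2\dot H^{-1/2}$ respectively, by
$$2^{\frac23(k-k_3)+\frac13(k_1-k_3)}\quad\text{and}\quad2^{\frac16(k-k_3)+\frac56(k_1-k_3)}.$$
Both are $O(2^{-d/6})$. For $d\le M$, put $u$ in $L^5L^5$, and put $v,w$ both in $L^{5/2}L^{20/3}$ or both in $L^{20/3}L^{20/3}$. These norms are controlled by interpolation and Bernstein's inequality. The last assertion of the lemma follows from $\|u\|_{L^5L^5}\le\|u\|_{L^2L^8}^{2/5}\|u\|_{L^\infty L^4}^{3/5}$.

For (3.3), both norms of $P_k(u_{k_1}g)$ are $\lesssim2^{-|k-k_1|/6}\|g\|_{L^\infty L^2}$. To see this, put $u_{k_1}$ in $L^\infty_x$ if $k_1\le k$. Otherwise put it in $L^2_x$ or $L^6_x$ and apply Bernstein's inequality to the output. ∎

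**Lemma 3.2.** *Let $d(k,k_1,k_2)\le M$ and $f=2^{-k}1_IP_k\mathcal N_{ij}(u_{k_1},v_{k_2})$. Then, with the left side taken over $\mathbb R$,*
$$\|f\|_W:=\|f\|_N+\|\Box^{-1}f\|_Z\lesssim_M[u_{k_1}]_{S^1}\|v_{k_2}\|_{S^1}.$$

*Proof.* Scale to $k=0$, normalize both $S^1$ norms, and extend by free waves. Constants may depend on $M$. Put $U=1_Iu_{k_1}$, $V=v_{k_2}$, $\eta=\|U\|_{L^2L^6}\lesssim1$ and $\mathcal N=P_0\mathcal N_{ij}$. Then $\|U\|_{S_{k_1}}\lesssim1$. By (2.8), $L^1L^2\subset W$ at unit frequency.

Fix $j_0\ll-M$. Write $U^\flat=Q_{\le j_0}U$ and $U^\sharp=U-U^\flat$, and likewise for $V$. Then
$$f=\mathcal N(U,V^\sharp)+\mathcal N(U^\sharp,V^\flat)+Q_{>j_0}\mathcal N(U^\flat,V^\flat)+\Phi_{j_0},\qquad \Phi_j=Q_{\le j}\mathcal N(Q_{\le j}U,Q_{\le j}V).$$
At these frequencies $Q_{\le j_0}$ has an integrable kernel. We estimate the first three terms with constants depending on $j_0$.

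- The first is $O(\eta)$ in $L^1L^2$, using $L^2L^\infty\times L^2L^2$.
- The second is $O(\eta^{1/2})$ in $L^1L^2$, using $L^2L^3\times L^2L^6$. Here we interpolate $U^\sharp$ between $L^2L^2$ and $L^2L^6$.
- The third is $O(\eta)$ in $L^2L^2\cap L^1L^\infty$, and therefore in $W$.

It remains to show $\|\Phi_{j_0}\|_W\lesssim2^{j_0/4}$ with a constant independent of $j_0$. The difference $\Phi_j-\Phi_{j-1}$ is a sum of three terms. In each, one of the three modulation cutoffs is $Q_j$, and the other two are $Q_{\le j}$ or $Q_{<j}$. All three spatial frequencies then lie within an angle $O(2^l)$ of one line, where $l=j/2+O_M(1)$.

Decompose the inputs into caps of size $2^l$. Each cap interacts with boundedly many others. The null form gains $2^l$, because each of its terms contains a derivative transverse to that line. The properties of $S_k$ and Bernstein's inequality give, for $U$ and likewise for $V$,
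$$\|P_l^\omega Q_{\le j}U\|_{\ell^2_\omega L^2L^\infty}\lesssim2^{l/2},\qquad \|P_l^\omega Q_{\le j}U\|_{\ell^2_\omega L^\infty L^2}\lesssim1,\qquad \|Q_jU\|_{L^2L^2}\lesssim2^{-l}.$$

If $Q_j$ falls on an input, the term is $O(2^l2^{-l}2^{l/2})$ in $L^1L^2$, on which $Q_{\le j}$ is uniformly bounded. If $Q_j$ falls on the output, the term is $O(2^{3l/2})$ in $L^2L^2$, hence $O(2^{l/2})$ in $N$. Since $2^{2l}P_0P_l^\omega Q_j\Box^{-1}$ has a uniformly integrable kernel, its contribution to $Z$ is
$$\lesssim2^{l/2}\cdot2^{-2l}\cdot2^l\cdot2^{l/2}2^{l/2}=2^{l/2}.$$
Thus $\|\Phi_j-\Phi_{j-1}\|_W\lesssim2^{j/4}$. The same $L^2L^2$ bound shows that $\Phi_j\to0$ as $j\to-\infty$. Summing gives $\|f\|_W\le C2^{j_0/4}+C_{j_0}\eta^{1/2}$, which implies the claim. ∎

For a potential $B=(B_0,B_x)$ with $\partial^jB_j=0$, define
$$\|B\|_{\mathcal A}=\|B_x\|_{\ell^1S^1}+\sup_{\|w\|_{S^1}\le1}\|B^\alpha\partial_\alpha w\|_N .$$
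By (2.8), for any divergence-free extension of $B_x$ to $\mathbb R$,
$$\|B\|_{\mathcal A}\lesssim\|B_x\|_{\ell^1S^1}+\|B_x\|_Z+\|B_0\|_{L^1L^\infty}.\tag{3.4}$$
Combining this with the energy estimate and Bernstein's inequality gives
$$\|\mathbf G(j)\|_{\mathcal A}\lesssim\|j\|_{\ell^1L^1L^2\cap\mathcal M},\qquad \|B\|_{\mathcal A}\lesssim\|B_x[t_0]\|_{\ell^1\mathcal H}\ \text{ if }\Box B_x=0,\ B_0=0.\tag{3.5}$$

**Lemma 3.3.** *For divergence-free $B$, let $\mathcal K_Bw=\sum_kP_{>k-C}B^j\,\partial_jw_k$. Then*
$$\|\mathbf A(u,v)\|_{\mathcal A}\lesssim[u]_{S^1}\|v\|_{S^1},\qquad \|\mathcal K_Bw\|_{N\cap\mathcal M}\lesssim[B]_{S^1}\|w\|_{S^1}.$$

*Proof.* Let $b=P_k\mathbf A(u_{k_1},v_{k_2})$, with the dyadic inputs normalized in $S^1$. We first show that $\|b\|_{\mathcal A}\lesssim2^{-c'd}$ for some $c'>0$. We may take $c\le1/6$. By (2.6), (2.7) and the proof of (3.1),
$$\|b_x\|_{S^1}+2^{3k/2}\|b_0\|_{L^2L^2}\lesssim2^{-cd}.$$

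Suppose $k\ge\min(k_1,k_2)-C_0$. Putting both inputs in $L^2L^\infty$ gives $\|b_0\|_{L^1L^\infty}\lesssim2^{-d/2}$. Now apply (2.9) and (3.4).

Otherwise $k_1=k_2+O(1)=k+d+O(1)$. Split $w=w'+w''$, where $w'=P_{\le k+C_0+\sigma d}\,w$ and $\sigma=c/3$. By (2.10) and square summation in $k_3$,
$$\|b^\alpha\partial_\alpha w''\|_N\lesssim2^{-c\sigma d}\|w\|_{S^1}.$$
By (2.6) and (2.7), $\|b^j\partial_jw'\|_N\lesssim2^{\sigma d}2^{-cd}\|w\|_{S^1}$. Finally,
$$\|b_0\partial_tw'\|_{L^1L^2}\le\|b_0\|_{L^2L^2}\|\partial_tw'\|_{L^2L^\infty}\lesssim2^{\frac32\sigma d-cd}\|w\|_{S^1}.$$
This proves the decay in $d$.

For $d\le M$ we use (3.4). Lemma 3.2 and (3.1) give the refined bound for $b_x$, extended by cutting off its source to $I$. Also $\|b_0\|_{L^1L^\infty}\lesssim_M\|u_{k_1}\|_{\mathcal D}\|v_{k_2}\|_{\mathcal D}$. The first estimate follows.

In $\mathcal K_Bw$ the output frequency is at most a constant times that of $B$. So (2.6) and (2.7) give the decay $2^{-cd}$ in $N$, and Lemma 3.2 handles $d\le M$. The $\mathcal M$ bound is contained in the proof of (3.1). ∎

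## 4. Stability

**Proposition 4.1.** *Let $(A,\phi)$ and $(A',\phi')$ be admissible solutions on $I=[t_0,t_1]$, with parameters $(\mu,\lambda)$ and $(\mu',\lambda')$. Suppose that $(A_x,\phi)$ and $(A_x',\phi')$ have $S^1(I)$ norm at most $K$. Write $\delta$ for differences between the two solutions, and put*
$$f=\mu\phi-\mu'\phi'+(\lambda-\lambda')|\phi|^2\phi .$$
*Then on $I$,*
$$\|\delta A_x\|_{\ell^1S^1}+\|\delta\phi\|_{S^1}+\|\delta A_0\|_Y\le C(K,\lambda')\big(\|\delta A_x[t_0]\|_{\ell^1\mathcal H}+\|\delta\phi[t_0]\|_{\mathcal H}+\|f\|_{L^1L^2\cap\mathcal M}\big).$$

*Proof.* Constants depend on $K$ and $\lambda'$. On any subinterval let $\mathcal X=\|\delta A_x\|_{\ell^1S^1}+\|\delta\phi\|_{S^1}$, which is finite.

*The temporal component.* By (2.3) and $L^{4/3}\subset\dot H^{-1}$, both $A_0$ and $A_0'$ are bounded in $L^\infty\dot H^1$. Moreover
$$(-\Delta+|\phi|^2)\delta A_0=\delta\operatorname{Im}(\phi\overline{\partial_t\phi})-\delta(|\phi|^2)A_0',$$
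so $\|\delta A_0\|_{L^\infty\dot H^1}\lesssim\mathcal X$. The covariant derivatives are therefore bounded in $L^\infty L^2$, and their differences are $O(\mathcal X)$ there. Now (2.1) and (3.3) give
$$\|A_0\|_Y+\|A_0'\|_Y\lesssim1,\qquad \|\delta A_0\|_Y\lesssim\mathcal X.\tag{4.1}$$

*Subdivision.* Given $\eta\in(0,1)$, divide $I$ into $O(\eta^{-2})$ intervals on which
$$\|(A,A',\phi,\phi')\|_{\mathcal D}+\|\partial_tA_0\|_{L^2\dot H^{1/2}}\le\eta .$$
Work on one such interval, with left endpoint $s$, and start $\Box^{-1}$ at $s$. Below, $o(1)$ is bounded by a function of $\eta,K,\lambda'$ that tends to $0$ with $\eta$. Put $\mathcal X_0=\|\delta A_x[s]\|_{\ell^1\mathcal H}+\|\delta\phi[s]\|_{\mathcal H}$.

*The potentials.* Let $B_x$ be the free wave with data $A_x[s]$, and let $B_0=0$. Then
$$A=B+\mathbf A(\phi,\phi)+\mathbf G(A|\phi|^2),\tag{4.2}$$
and likewise for $A'$. Subtracting,
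$$\delta A=\delta B+\mathbf A(\phi+\phi',\delta\phi)+\mathbf G(\delta(A|\phi|^2)).$$
Every nonlinear term contains a factor that is small in $\mathcal D$. Lemma 3.3, (3.2), (3.5) and (4.1) give
$$\|A-B\|_{\mathcal A}=o(1),\qquad \|\delta A\|_{\mathcal A}\lesssim\mathcal X_0+o(1)\mathcal X.\tag{4.3}$$
In particular $\|B\|_{\mathcal D}=o(1)$.

*The scalar field.* By (2.2),
$$\Box_B^p\delta\phi=-2i\mathcal K_B\delta\phi-2i(A-B)^\alpha\partial_\alpha\delta\phi-2i\,\delta A^\alpha\partial_\alpha\phi'+i\,\delta\big((\partial_tA_0)\phi\big)+\delta\big(A^\alpha A_\alpha\phi+\lambda'|\phi|^2\phi\big)+f .$$
We estimate the terms on the right.

- The first is $o(1)\mathcal X$ in $N\cap\mathcal M$, by Lemma 3.3.
- The second and third are $O(\mathcal X_0)+o(1)\mathcal X$ in $N$, by (4.3).
- The fourth equals $i(\partial_tA_0)\delta\phi+i(\partial_t\delta A_0)\phi'$. It is $O(\eta\mathcal X)$ in $L^1L^2$, using $L^2L^{8/3}\times L^2L^8$ and $\dot H^{1/2}\subset L^{8/3}$.
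- The second, third and fourth are $o(1)\mathcal X$ in $\mathcal M$, by (3.1). The small factor is $A-B$, $A_0$ or $\phi'$.
- The cubic terms are $o(1)\mathcal X$ in $N\cap\mathcal M$, by Lemma 3.1.

Theorem B and (4.3) now give
$$\mathcal X\lesssim\mathcal X_0+\|f\|_{L^1L^2\cap\mathcal M}+o(1)\mathcal X .$$
Fix $\eta=\eta(K,\lambda')$ so small that the last term is absorbed. Iterate over the intervals, and use (2.5) and (4.1). ∎

Call an admissible solution *$E$-bounded* on $I$ if $\sup_I\mathcal E\le E$ and, when $\mu\neq0$, also $\sup_I\|\phi\|_{\dot H^{-1}}\le E$. When $\mu\ne0$ this implies
$$\|\phi(t)\|_{L^2}\lesssim_E1,\qquad \|\phi_k(t)\|_{L^2}\lesssim_E2^{-|k|}.\tag{4.4}$$

**Corollary 4.2.** *There are $K_1,\eta>0$, depending on $E,\lambda,\mu$, with the following property. Suppose a solution is $E$-bounded on $I=[t_0,t_1]$ and $|\mu||I|\le\eta$. If $\lambda>0$, suppose also that $\|\phi\|_{L^5(I\times\mathbb R^4)}\le\eta$. Then $\|(A_x,\phi)\|_{S^1(I)}\le K_1$.*

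*Proof.* Let $(A',\phi')$ solve massless MKG with the same data at $t_0$. By Theorem A its $S^1$ norm is at most $K_0(E)$. Put $K_1=K_0+1$ and $n(t)=\|(A_x,\phi)\|_{S^1([t_0,t])}$.

By smoothness, the energy estimate and (2.4), the $S^1$ norm is at most $C(E)$ on all subintervals of some length $\sigma>0$. Here $\sigma$ may depend on the solution. By (2.5) there is $K_2(E)\ge K_1$ such that, if $t=t_0$ or $n(t)\le K_1$, then $n(t')\le K_2$ for $t'=\min(t+\sigma,t_1)$.

On $[t_0,t']$, (3.2) and (4.4) show that
$$\|\mu\phi+\lambda|\phi|^2\phi\|_{L^1L^2\cap\mathcal M}\to0\quad\text{as }\eta\to0,$$
uniformly in the solution. For $\eta$ small, Proposition 4.1 with $\mu'=\lambda'=0$ therefore gives $n(t')\le K_0+1$. Finitely many such steps cover $I$. ∎

## 5. Potential energy in a cone

In this section $\lambda>0$. Put $h=|\phi|^2$ and
$$\mathsf T_{\alpha\beta}=F_{\alpha\gamma}F_\beta{}^\gamma+\operatorname{Re}(D_\alpha\phi\overline{D_\beta\phi})-\mathbf m_{\alpha\beta}\Big(\tfrac14F^{\gamma\nu}F_{\gamma\nu}+\tfrac12D^\gamma\phi\overline{D_\gamma\phi}+\tfrac\lambda4h^2\Big).$$
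Then $\mathcal E=\int\mathsf T_{00}$ and $(\sum_j\mathsf T_{0j}^2)^{1/2}\le\mathsf T_{00}$. The equations give
$$\partial^\alpha\mathsf T_{\alpha\beta}=\mu\operatorname{Re}(\bar\phi D_\beta\phi),\qquad \tfrac12\Box h=D^\alpha\phi\overline{D_\alpha\phi}+\lambda h^2+\mu h.\tag{5.1}$$
Let $r=|x|$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Let $e_1,e_2,e_3$ be an orthonormal frame tangent to the spheres. Then
$$\mathsf T_{LL}=\sum_iF(L,e_i)^2+|D_L\phi|^2,\qquad \mathsf T_{L\underline L}=F_{0r}^2+\sum_{i<j}F(e_i,e_j)^2+\sum_i|D_{e_i}\phi|^2+\tfrac\lambda2h^2,$$
and $\mathsf T_{\underline L\,\underline L}$ is given by the first formula with $\underline L$ in place of $L$. The energy flux density through an outgoing cone is $\mathsf T_{0L}=\frac12(\mathsf T_{LL}+\mathsf T_{L\underline L})$. By (2.4) and the Hardy and trace inequalities,
$$\int_{\mathbb R^4}\frac h{r^2}\,dx+\sup_{R>0}\frac1R\int_{r=R}h\,dS\le C(\mathcal E).\tag{5.2}$$

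**Proposition 5.1.** *For all $E,\lambda,\gamma>0$ there is $\kappa\in(0,1)$ with the following property. If an admissible solution on $[\kappa T,T]$ satisfies*
$$\mathcal E\le E,\qquad |\mu|T^2\le\kappa,\qquad \int_{\kappa T}^T\int_{r=t}\mathsf T_{0L}\,dS\,dt\le\kappa,$$
*then $\int_{r\le T}|\phi(T)|^4\,dx\le\gamma$.*

*Proof.* The scaling $(A,\phi)\mapsto T(A,\phi)(T\cdot)$ replaces $\mu$ by $\mu T^2$. It preserves $\lambda$, $\mathcal E$ and the two integrals. So assume $T=1$. Suppose the claim fails along a sequence of solutions with $\kappa\to0$. We omit the sequence index and pass to subsequences freely. Constants depend on $E$ and $\lambda$.

**Step 1: a monotone quantity.** We extend the identity of [OT3] to (1.1). Let $\epsilon=\kappa^{1/2}$. In the region $r\le t$ put
$$s=t+\epsilon,\qquad \rho=\sqrt{s^2-r^2},\qquad a=\frac{s+r}\rho\ge1,\qquad X=\frac{s\partial_t+r\partial_r}\rho=\tfrac12(aL+a^{-1}\underline L).$$
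Let $\psi=D_X\phi+\phi/\rho$. Since $\partial_\alpha X_\beta=\rho^{-1}(\mathbf m_{\alpha\beta}+X_\alpha X_\beta)$, (5.1) gives
$$\partial^\alpha(\mathsf T_{\alpha\beta}X^\beta)=\rho^{-1}\big(|\iota_XF|_{\mathbf m}^2+|D_X\phi|^2-\tfrac12\Box h\big)+\mu\operatorname{Re}(\bar\phi\psi).\tag{5.3}$$
The covector $\iota_XF$ annihilates $X$, so its Minkowski square satisfies
$$|\iota_XF|_{\mathbf m}^2\ge\frac{\rho^2}{s^2}\sum_j(\iota_XF)_j^2.\tag{5.4}$$

For a pair of functions define $\operatorname{Div}(q,\underline q)=-\frac1{4r^3}\big(\underline L(r^3q)+L(r^3\underline q)\big)$. Up to a divergence on the spheres, the left side of (5.3) is $\operatorname{Div}(2\mathsf T(X,L),2\mathsf T(X,\underline L))$. Take
$$q=a\frac{Lh}r+(a+a^{-1})\frac h{r^2},\qquad \underline q=-a^{-1}\frac{\underline Lh}r+(a+a^{-1})\frac h{r^2}.$$
Direct differentiation, using $a+a^{-1}=2s/\rho$ and $a-a^{-1}=2r/\rho$, gives
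$$\operatorname{Div}(q,\underline q)=\frac1{2\rho}\Big(-h_{tt}+h_{rr}+\frac3rh_r\Big)+\frac{Xh}{\rho^2}+\frac h{\rho^3}.\tag{5.5}$$
The sums $p=2\mathsf T(X,L)+q$ and $\underline p=2\mathsf T(X,\underline L)+\underline q$ are nonnegative:
$$p=a\Big(\sum_iF(L,e_i)^2+\Big|D_L\phi+\frac\phi r\Big|^2\Big)+a^{-1}\Big(\mathsf T_{L\underline L}+\frac h{r^2}\Big),$$
$$\underline p=a^{-1}\Big(\sum_iF(\underline L,e_i)^2+\Big|D_{\underline L}\phi-\frac\phi r\Big|^2\Big)+a\Big(\mathsf T_{L\underline L}+\frac h{r^2}\Big).$$
In particular,
$$\lambda h^2\le p+\underline p\lesssim a\Big(\mathsf T_{0L}+\frac h{r^2}\Big)+a^{-1}\mathsf T_{00}.\tag{5.6}$$

Set $\Pi(t)=\frac14\int_{r\le t}(p+\underline p)\,dx$ and $\Xi=\rho^{-1}(|\iota_XF|_{\mathbf m}^2+|\psi|^2)$. Add (5.3) and (5.5) and integrate. There is no contribution from $r=0$, and we obtain
$$\Pi'(t)=\frac12\int_{r=t}p\,dS-\int_{r\le t}\big(\Xi+\mu\operatorname{Re}(\bar\phi\psi)\big)\,dx .$$
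We have $|\mu\bar\phi\psi|\le\frac12\Xi+\frac12\mu^2\rho h$. On $r=t\le1$ we have $p\lesssim\epsilon^{-1/2}(\mathsf T_{0L}+h/r^2)$ and $h^2\lesssim\mathsf T_{0L}$. By Cauchy–Schwarz,
$$\int_\epsilon^1\int_{r=t}p\,dS\,dt\lesssim\epsilon^{-1/2}\big(\kappa+\kappa^{1/2}|\log\epsilon|^{1/2}\big)\to0 .$$
Therefore, uniformly for $\epsilon\le t_1\le t_2\le1$,
$$\Pi(t_2)+\frac12\int_{t_1}^{t_2}\int_{r\le t}\Xi\le\Pi(t_1)+o(1).\tag{5.7}$$
At $t=\epsilon$ we have $a\le\sqrt3$, so $\Pi(\epsilon)\lesssim1$.

**Step 2: an almost self-similar window.** The interval $[\epsilon^{1/2},1]$ contains $\gtrsim|\log\epsilon|$ disjoint intervals of the form $[t_*,4t_*]$. By (5.7) we can choose one over which the integral of $\Xi$ tends to zero.

Rescale this interval to $[1,4]$. The values of $\Pi$ and the integral of $\Xi$ are unchanged. The rescaled $\epsilon$ and $\mu$ still tend to zero. Let $\Omega=\{1<t<4,\ r<t\}$, let $\Gamma$ be its lateral boundary, and put $y=x/t$. By (5.4) and the energy bound,
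$$D_0\phi+y^jD_j\phi+\phi/t\to0,\qquad F_{0j}+y^kF_{kj}\to0\qquad\text{in }L^2(\Omega).\tag{5.8}$$
Since the flux tends to zero,
$$\phi,\quad \iota_LF,\quad\text{and the pullback of }F\text{ to }\Gamma\quad\text{tend to }0\text{ in }L^2(\Gamma).\tag{5.9}$$
The same holds for $D_L\phi$. Below, $\theta\in C_c^\infty(1,4)$ is an arbitrary nonnegative function of $t$.

**Step 3: the scalar field.** This is an approximate form of the rigidity computation in [KL, §8.3]. Spatial integrals are over $r\le t$, and $\approx$ means equality up to an error tending to zero in $L^1(1,4)$.

Put $m(t)=\int h$. Integration by parts and (5.9) give $\int y\cdot\nabla h\approx-4m/t$. Then (5.8) gives
$$\int\operatorname{Re}(\bar\phi D_0\phi)\approx\frac mt,\qquad \Big(\frac mt\Big)'\approx\frac m{t^2},\qquad \int|D_0\phi|^2\approx\int|y^jD_j\phi|^2-\frac{3m}{t^2}.$$
By the second identity in (5.1),
$$\frac d{dt}\int\operatorname{Re}(\bar\phi D_0\phi)\approx\int\big(|D_0\phi|^2-|D_x\phi|^2-\lambda h^2\big).$$
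Multiply by $\theta$ and integrate in time. After two integrations by parts, the left side becomes $\int\theta m/t^2\,dt+o(1)$. Hence
$$\iint_\Omega\theta\Big((1-|y|^2)|D_x\phi|^2+\frac{4h}{t^2}+\lambda h^2\Big)\to0.\tag{5.10}$$
Since $\theta$ is arbitrary and $\phi$ is bounded in $L^\infty L^4$, we get $\phi\to0$ in $L^4(\Omega)$. Thus $J\to0$ in $L^{4/3}(\Omega)$.

**Step 4: the Maxwell field.** Let $\widetilde F$ be a weak-$*$ limit of $1_\Omega F$ in $L^\infty((1,4);L^2(\mathbb R^4))$. The boundary terms in the divergence and exterior derivative of $1_\Omega F$ involve only the components of $F$ listed in (5.9). So $\widetilde F$ solves the vacuum Maxwell equations on $(1,4)\times\mathbb R^4$.

Let $S=t\partial_t+x\cdot\nabla$. By (5.8) and antisymmetry, $\iota_S\widetilde F=0$. Cartan's formula gives $\mathcal L_S\widetilde F=0$, so the components of $\widetilde F$ are homogeneous of degree $-2$. By homogeneity, $\widetilde F$ extends to a finite energy vacuum solution on $t>0$, supported in $r\le t$.

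The Maxwell evolution is unitary on $L^2$. Hence $\widetilde F(t)$ has a strong limit as $t\to0$, with the same norm. This limit is supported at the origin, so it vanishes. Thus $\widetilde F=0$, that is, $F\rightharpoonup0$ in $L^2(\Omega)$.

Now integrate the identity
$$\tfrac12F^{\alpha\beta}F_{\alpha\beta}=\partial_\alpha(F^{\alpha\beta}A_\beta)-A_\beta J^\beta$$
against $\theta1_\Omega$. By (2.4), $A$ is bounded in $H^1(\Omega)\cap L^4(\Omega)$. It is therefore bounded in $L^2(\Gamma)$ and precompact in $L^2(\Omega)$. The boundary term tends to zero by (5.9). The current term tends to zero by Step 3. The term $\iint\theta'F^{0j}A_j$ tends to zero by weak–strong convergence. Thus
$$\iint_\Omega\theta\Big(\sum_{j<k}F_{jk}^2-\sum_jF_{0j}^2\Big)\to0 .$$
Since $\sum_j(y^kF_{kj})^2\le|y|^2\sum_{j<k}F_{jk}^2$, (5.8) yields
$$\iint_\Omega\theta\,(1-|y|^2)\sum_{j<k}F_{jk}^2\to0.\tag{5.11}$$

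**Step 5: conclusion.** Fix $\sigma\in(0,1)$ and consider the region $2\le t\le3$, $r\le t-\sigma$. By (5.8), (5.10) and (5.11), $\mathsf T_{00}\to0$ in $L^1$ there. The same holds for $h/r^2$, by Hardy's inequality applied to a cutoff of $|\phi|$. The weight $a$ is bounded in this region, so the integral of $p+\underline p$ over it tends to zero.

In the remaining layer $0\le t-r\le\sigma$ we have $a\lesssim(t-r)^{-1/2}$ and $a^{-1}\lesssim(\sigma+\epsilon)^{1/2}$. On each cone $t-r=u$, $2\le t\le3$, the integral of $\mathsf T_{0L}+h/r^2$ is $O(1)$, by the energy identity and (5.2). So (5.6) bounds the contribution of the layer by
$$C\int_0^\sigma u^{-1/2}du+C(\sigma+\epsilon)^{1/2}.$$
Since $\sigma$ is arbitrary, $\int_2^3\Pi\,dt\to0$.

In the original variables, $\Pi$ therefore tends to zero at some sequence of times in $[\epsilon,1]$. By (5.7), $\Pi(1)\to0$. By (5.6), $\int_{r\le1}|\phi(1)|^4\to0$, a contradiction. ∎

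## 6. The a priori bound

**Proposition 6.1.** *There are $K,\eta_1>0$, depending on $E,\lambda,\mu$, such that every $E$-bounded solution on a compact interval $I$ with $|\mu||I|\le\eta_1$ satisfies $\|(A_x,\phi)\|_{S^1(I)}\le K$.*

*Proof.* For $\lambda=0$ this is Corollary 4.2. Let $\lambda>0$, take $\eta$ from that corollary, and require $\eta_1\le\eta$. Constants depend on $E,\lambda,\mu$. By (4.4), if $\eta_1$ is small the source in the energy identity satisfies
$$|\mu|\int_I\int|\phi||D_0\phi|\le1.\tag{6.1}$$

Divide $I$ into consecutive intervals $I_1,\dots,I_n$ with $\|\phi\|_{L^5(I_i\times\mathbb R^4)}=\eta$, and at most one remaining interval on which this norm is smaller. On each of them the $S^1$ norm is at most $K_1$. By (2.5) it suffices to bound $n$.

**Step 1: each $I_i$ contains a bubble.** On $I_i$ we have $\eta\le\|\phi\|_{L^3L^6}^{3/5}\|\phi\|_{L^\infty L^4}^{2/5}$, so $\|\phi^3\|_{L^1L^2}\gtrsim1$. By (3.2), $\|\phi_k\|_{L^5L^5}\gtrsim1$ for some $k$.

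Since $\|\phi_k\|_{L^\infty L^5}\lesssim2^{k/5}$, we get $|I_i|\gtrsim2^{-k}$. Since $\|\phi_k\|_{L^4L^4}\lesssim2^{-k/4}$, we get $\|\phi_k\|_{L^\infty L^\infty}\gtrsim2^k$. Also $|\partial_t\phi_k|\lesssim2^{2k}$. So there is a point $(t_i,z)\in I_i\times\mathbb R^4$ with
$$|\phi_k(t_i,z)|\gtrsim2^k,\qquad r_i:=\operatorname{dist}(t_i,\partial I_i)\gtrsim2^{-k}.$$
The decay of the kernel of $P_k$ and the $L^4$ bound give $\int_{|x-z|\le C2^{-k}}|\phi(t_i)|^4\gtrsim1$. Cover this ball by boundedly many balls of radius $r_i$. We obtain $\gamma=\gamma(E,\lambda,\mu)>0$ and points $x_i$ such that
$$\int_{|x-x_i|\le r_i}|\phi(t_i)|^4\ge2\gamma,\qquad r_i+r_j\le|t_i-t_j|\quad(i\ne j).\tag{6.2}$$

Let $\kappa=\kappa(E,\lambda,\gamma)$ be given by Proposition 5.1. Decrease $\eta_1$ so that $9|\mu||I|^2\le\kappa$. Call a pair $i\neq j$ *far* if $|x_i-x_j|>2|t_i-t_j|$, and *near* otherwise. By Ramsey's theorem, it suffices to bound the size of a pairwise far family and of a pairwise near family.

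**Step 2: far families.** In a far family, the balls in (6.2) have mutual distances at least $|t_i-t_j|$. Hence there is a $1$-Lipschitz function $\vartheta:\mathbb R^4\to I$ equal to $t_i$ on the $i$-th ball. The energy identity between $t=\min I$ and the graph of $\vartheta$, together with (6.1), gives
$$\int(\mathsf T_{00}+\partial^j\vartheta\,\mathsf T_{0j})(\vartheta(x),x)\,dx\le E+1 .$$
The integrand is nonnegative, and each ball contributes at least $\lambda\gamma/2$. So the family has at most $2(E+1)/(\lambda\gamma)$ members.

**Step 3: near families.** Fix an integer $\Lambda\ge6/\kappa$. Suppose a near family has at least $2\Lambda^{2\nu}$ members. We bound $\nu$.

Let $\Sigma_0$ be the set of its times. Divide the convex hull of $\Sigma_q$ into $\Lambda$ equal intervals, and let $\Sigma_{q+1}$ be the part of $\Sigma_q$ in the most populated one. Choose a member $(t_*,x_*)$ with $t_*\in\Sigma_{2\nu}$. For each $q<2\nu$, an endpoint of $\Sigma_q$ has distance from $t_*$ between $\frac12\operatorname{diam}\Sigma_q$ and $\operatorname{diam}\Sigma_q$. At least $\nu$ of these endpoints lie on the same side of $t_*$.

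Translate $(t_*,x_*)$ to the origin, and reverse time if necessary. We obtain bubbles at times
$$0<\tau_1<\dots<\tau_\nu,\qquad 3\tau_i\le\kappa\tau_{i+1}.$$
By nearness and (6.2), the ball at time $\tau_i$ lies in $r\le3\tau_i$.

Let $\mathcal E_i=\int_{r\le3\tau_i}\mathsf T_{00}(\tau_i)$ and $T_i=\tau_{i+1}+2\tau_i$. Let $\mathcal F_i$ be the flux through the cone $r=t+2\tau_i$ for $\tau_i\le t\le\tau_{i+1}$. The energy identity gives
$$\mathcal E_{i+1}-\mathcal E_i=\mathcal F_i+\int_{T_i\le r\le3\tau_{i+1}}\mathsf T_{00}(\tau_{i+1})+\mathrm{err}_i,\qquad \sum_i|\mathrm{err}_i|\le1.\tag{6.3}$$

Suppose $\mathcal F_i\le\kappa$. Since $\kappa T_i\ge3\tau_i$ and $T_i\le3|I|$, Proposition 5.1 applies in the time variable $t+2\tau_i$. It gives $\int_{r\le T_i}|\phi(\tau_{i+1})|^4\le\gamma$. By (6.2), the integral in (6.3) is then at least $\lambda\gamma/4$.

So for every $i$, the first two terms on the right of (6.3) add up to at least $\min(\kappa,\lambda\gamma/4)$. Summing in $i$ gives
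$$(\nu-1)\min(\kappa,\lambda\gamma/4)\le E+1 .$$
This bounds $\nu$, and hence $n$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

By time reversal we consider only $t\ge0$. Let $[0,T_*)$ be the maximal interval of existence from Lemma 2.1.

*A priori bounds.* If $\mu=0$, then $\mathcal E$ is conserved. Proposition 6.1 bounds the $S^1$ norm on every compact subinterval by $K(E,\lambda)$.

Let $\mu\ne0$ and $T<\infty$. We have
$$\mathcal E'=-\mu\int\operatorname{Re}(\bar\phi D_0\phi),\qquad \frac d{dt}\|\phi\|_{L^2}^2=2\int\operatorname{Re}(\bar\phi D_0\phi).$$
So $\mathcal E+\|\phi\|_{L^2}^2$ grows at most exponentially. Its initial value is controlled by $E$, because $\|\phi\|_{L^2}^2\le\|\phi\|_{\dot H^{-1}}\|\phi\|_{\dot H^1}$.

By (2.2) and (2.4), $\Box\phi-\mu\phi$ is bounded in $L^{4/3}\subset\dot H^{-1}$ for $t<\min(T,T_*)$. Hence
$$\|\partial_t^2P_{\le0}\phi\|_{\dot H^{-1}}\lesssim1+\|P_{\le0}\phi\|_{\dot H^{-1}}.$$
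By Gronwall's inequality the solution is $E'$-bounded for these times, with $E'=E'(E,\lambda,\mu,T)$. Proposition 6.1 and (2.5) then give the bound in (b) on the interval of existence.

*Global existence.* Suppose $T_*<\infty$. The $S^1$ norms on compact subintervals of $[0,T_*)$ are uniformly bounded. Apply Proposition 4.1 to the solution and its spatial translate by $z$. The data differ by $O(|z|)$ in $\ell^1\mathcal H\times\mathcal H$. By (2.4) and (4.4), $f=\mu(\phi-\phi(\cdot+z))$ is $O(|z|)$ in $L^1L^2\cap\mathcal M$. Dividing by $|z|$ and letting $z\to0$ gives
$$\|\nabla_x(A_x,\phi)\|_{\mathcal R([0,T_*))}+\|\nabla_x^2A_0\|_{L^\infty([0,T_*);L^2)}<\infty .$$
It follows that $\|P_k(A_x,\phi)\|_{L^2L^\infty}\lesssim2^{-|k|/2}$, so $(A_x,\phi)\in L^2L^\infty$. The $L^2_x$ norms of $A_x$ and $\phi$ are bounded by integration in time. Thus $\|U\|_2$ is bounded as well. Lemma 2.1 continues the solution, a contradiction. So $T_*=\infty$.

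The Lipschitz estimate in (a) is now Proposition 4.1 with $f=0$.

*Scattering.* Let $\mu=0$. Use (4.2) on $[0,T]$, and note that $A_x[0]\in\ell^1\mathcal H$ for admissible data. Lemmas 3.1 and 3.3, together with (2.7), (3.5) and (4.1), give
$$\sup_T\|\Box(A_x,\phi)\|_{N([0,T])}<\infty .$$

For $f\in N$, the $L^2$-valued functions $t\mapsto\int_0^te^{\pm is|\nabla|}f(s)\,ds$ have $2$-variation $\lesssim\|f\|_N$. For $L^1L^2$ this is immediate. For $X_1^{0,-1/2}$ it is the standard embedding of $\dot B^{1/2}_{2,1}(\mathbb R;L^2)$ into the functions of bounded $2$-variation. The spatial frequencies are then square summed.

A function of bounded $2$-variation on $[0,\infty)$ has a limit at infinity. So the Duhamel integrals converge, and $A_x$ and $\phi$ scatter in $\mathcal H$. ∎

### Proof of Theorem 2

Every smooth solution can be put in the temporal gauge $A_0=0$ without changing its data. In that gauge, $(A_j,F_{\alpha\beta},\phi,D_\alpha\phi)$ satisfies a semilinear symmetric hyperbolic system with propagation speed one. So two smooth temporal solutions whose data agree on $|x|<R$ agree on $|x|+|t|<R$. This gives uniqueness. For existence, it suffices to construct for each $R$ a global solution with the prescribed data on $|x|<R$.

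Choose a real $\chi\in C_c^\infty$ equal to $1$ on $|x|\le2R$. Choose a real $\tilde\chi\in C_c^\infty(|x|<2R)$ equal to $1$ on $|x|\le R$. Put
$$b=-\Delta^{-1}\big(\chi^2\operatorname{Im}(f\bar g)\big),\qquad \zeta=\Delta^{-1}\partial^j(\chi a_j).$$
By the Gauss constraint, $e+\nabla b$ is divergence free on $|x|<2R$. By the Poincaré lemma, $e_j+\partial_jb=\partial^k\omega_{jk}$ there, with $\omega$ smooth and antisymmetric. The data
$$A_j[0]=\big(\chi a_j-\partial_j\zeta,\ \partial^k(\tilde\chi\omega_{jk})\big),\qquad \phi[0]=e^{i\zeta}\chi\,(f,\ g-ibf)$$
are admissible, and (2.3) gives $A_0(0)=b$. Theorem 1 provides a global solution.

Apply the gauge transformation $(A,\phi)\mapsto(A-d\tilde\zeta,e^{i\tilde\zeta}\phi)$ with $\tilde\zeta=-\zeta+\int_0^tA_0\,ds$. The result is a global smooth temporal solution with data $(a,e,f,g)$ on $|x|<R$. By uniqueness, these solutions patch together as $R\to\infty$. ∎
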